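\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}\newcommand{\cQ}{\mathcal Q}\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}\newcommand{\cM}{\mathcal M}\newcommand{\fk}{\mathfrak k}
\newcommand{\eps}{\varepsilon}\newcommand{\ph}{\varphi}\newcommand{\vt}{\vartheta}
\newcommand{\as}{\mathrm{as}}
\newcommand{\Hs}{H_{\mathrm s}}\newcommand{\Ps}{P_{\mathrm s}}
\newcommand{\vs}{v_{\mathrm s}}\newcommand{\Pf}{P_{\mathrm f}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\DeclareMathOperator{\Ran}{Ran}\DeclareMathOperator{\In}{In}\DeclareMathOperator{\Out}{Out}
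\DeclareMathOperator{\spec}{spec}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\slim}{s-lim}\DeclareMathOperator*{\wlim}{w-lim}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{\scshape Asymptotic Completeness near the Mass Shell of the Renormalized Massless Nelson Model at Arbitrary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study scattering in the translation-invariant massless Nelson model in three dimensions, with neither an ultraviolet nor an infrared cutoff. The fiber operators of this model have no ground states, so the particle is an infraparticle.

For every non-zero coupling constant we construct isometric Bloch--Nordsieck wave operators, with no restriction on the momentum of the particle, and we prove that they are complete on an open neighborhood of the mass shell, after a closed null set of total momenta is removed. Every state in this region is asymptotically a single particle slower than light, accompanied by free bosons in the coherent representation fixed by its velocity. The scattering operator is unitary there.

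\medskip\noindent
{\footnotesize\emph{Keywords:} Nelson Model, Infraparticle, Compton Scattering, Asymptotic Completeness}
\end{abstract}

\section{Introduction}

This paper proves asymptotic completeness of Compton scattering near the mass shell of the renormalized massless Nelson model. There is no cutoff, the coupling constant is arbitrary, and no spectral hypothesis or bound on the number of soft bosons is assumed.

We first describe the problem informally; precise definitions follow in Section~\ref{sec:model}. At total momentum $\xi\in\R^3$, the model of Nelson \cite{Nel64} is given by
\[
H(\xi)=|\xi-d\Gamma(k)|^2+d\Gamma(|k|)-g\int|k|^{-1/2}(a_k^\dagger+a_k)\,dk+(\text{infinite constant}).
\]
The graph of $E(\xi)=\inf\spec H(\xi)$ is the mass shell. Dam and Hinrichs \cite{DH22}, extending \cite{Dam20}, showed that $E(\xi)$ is never an eigenvalue if $g\neq0$. The one-particle states from which scattering states are usually built therefore do not exist, and one has to ask what the states of the model look like at large times.

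The expected answer goes back to Bloch and Nordsieck \cite{BN37}. It was put into mathematical form by Fr\"ohlich \cite{Fro73} and by Fr\"ohlich, Morchio and Strocchi \cite{FMS79}. Asymptotically there should be a free particle with some momentum $p$ and energy $E(p)$, and a free field. The field should be in the non-Fock coherent representation determined by
\[
f_p(k)=\frac{g\,|k|^{-1/2}}{|k|-k\cdot\nabla E(p)} .
\]
The conjecture has two parts: such states exist, and there are no others. Theorem~\ref{thm:main} proves the first part for almost all $p\in\R^3$, and the second in an open region of the energy-momentum spectrum that contains almost all of the mass shell. The width of this region depends on $g$ and $\xi$, and our proof does not make it explicit. We do not prove completeness far above the mass shell, where one would also have to exclude stable excited states of the dressed particle.

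\medskip
For small coupling, small momenta and an ultraviolet cutoff, infraparticle scattering states were constructed by Pizzo \cite{Piz03,Piz05}. See \cite{BDG21} for another construction and \cite{CFP10} for the Pauli--Fierz model. The weakly coupled mass shell without cutoffs is treated in \cite{BDP12}. At arbitrary coupling, non-Fock ground states are known to exist for almost all momenta in a ball if there is an ultraviolet cutoff \cite{HHS23}, and at $\xi=0$ if there is none \cite{FHV26}. None of these works addresses completeness.

The closest result on completeness is that of Fr\"ohlich, Griesemer and Schlein \cite{FGS04}. It holds at low energy and requires small coupling, an ultraviolet cutoff and an infrared cutoff, the last of which removes the infraparticle. For massive bosons, completeness is known for confined particles \cite{DG99,Amm00}, and below the two-boson threshold in the translation-invariant case \cite{DM15}. For massless bosons it is known for weakly coupled infrared regular spin-boson models \cite{DGK15,FS14}, and for atoms under an assumed bound on the boson number \cite{FS14}. No such bound can hold in our model, where infinitely many bosons are emitted.

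\medskip
The proof has three parts. In Section~\ref{sec:fiber} we control the fiber operators with infrared cutoff $\sigma$ as $\sigma\to0$. Adding the soft modes shell by shell is Pizzo's idea \cite{Piz03}. Here the small parameter is not $g$ but the fluctuation of the velocity at low energy. It is small at almost every $\xi$ by convexity, and it improves from scale to scale. The induction is started by a Perron--Frobenius argument in the cone used in \cite{Fro74,Miy19,Lam20}.

Section~\ref{sec:relax} contains the main new step. We split the field into incoming and outgoing parts, in the spirit of Enss \cite{Ens78}. An energy balance shows that, in a state at distance $\delta$ from the mass shell, the energy still to be radiated exceeds the energy still to arrive by at most $o(\delta)$. We apply this repeatedly after removing the bosons that have already left, using the Fock space partition of unity of \cite{DG99}. As a result, the energy remaining at time $T$ is at most $T^{-1+3\eps}$, for a small fixed $\eps$. This decay replaces the bound on the boson number. In Section~\ref{sec:proof} we show that so little energy is scattered in an explicit way, which gives the wave operators and their completeness together.

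\section{Notation, Model and Main Result}\label{sec:model}

\subsection{Fock Space Operators}

Let $\cF$ be the bosonic Fock space over $L^2(\R^3)$, with vacuum $\Omega$ and pointwise annihilation operators $a_k$. Its elements are functions of a finite configuration $K=\{k_1,\dots,k_j\}$. We write $\omega=|k|$, $n=k/|k|$, $N=d\Gamma(1)$, $\Pf=d\Gamma(k)$ and
\[
\ph(h)=a^\dagger(h)+a(h),\qquad W(h)=e^{a^\dagger(h)-a(h)},\qquad W(h)^*a_kW(h)=a_k+h(k).
\]
Recall that $\|\ph(h)\psi\|\le2\|\omega^{-1/2}h\|\|d\Gamma(\omega)^{1/2}\psi\|+\|h\|\|\psi\|$. For $I\subset(0,\infty)$, let $1_I$ be the indicator function of $\{\omega\in I\}$ and $\cF_I$ the Fock space over $1_IL^2(\R^3)$. We put $\cF_\sigma=\cF_{(\sigma,\infty)}$ and embed these spaces in $\cF$ by tensoring with the vacuum. Inequalities between operators are meant in the form sense.

\subsection{The Renormalized Nelson Model}

The sign of the coupling is changed by $(-1)^N$, so we fix $g>0$ and put $v(k)=-g\omega^{-1/2}$. For $0\le\sigma<\Lambda$ define, on $\cF_\sigma$,
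\[
H_{\sigma,\Lambda}(\xi)=|\xi-\Pf|^2+d\Gamma(\omega)+\ph(v1_{(\sigma,\Lambda]})+\int_{|k|\le\Lambda}\frac{v(k)^2}{\omega+\omega^2}\,dk .
\]
The next statement is contained in \cite[Proposition 2.5, Theorem 2.6, Section 3 and Lemma 4.3]{DH22}, which builds on \cite{Nel64,Can71,GW18}.

\begin{prop}\label{prop:known}
Let $\sigma\ge0$. The operators $H_{\sigma,\Lambda}(\xi)$ are bounded below uniformly in $\xi$ and $\Lambda$, and they have a norm resolvent limit $H_\sigma(\xi)$ as $\Lambda\to\infty$. Its form domain is independent of $\xi$ and contained in $\cD(d\Gamma(\omega)^{1/2})$. On this domain,
\begin{equation}\label{eq:shift}
H_\sigma(\xi+q)=H_\sigma(\xi)+q\cdot u+|q|^2,\qquad u=u(\xi):=2(\xi-\Pf).
\end{equation}
For $\sigma=0$, the infimum $E(\xi)$ of the spectrum satisfies $E(\xi)\ge E(0)$ and $E(\xi-q)+|q|\ge E(\xi)$.
\end{prop}

We put $E_\sigma(\xi)=\inf\spec H_\sigma(\xi)$ and $X_\sigma(\xi)=H_\sigma(\xi)-E_\sigma(\xi)$, and we drop the index if $\sigma=0$. By \eqref{eq:shift}, $H_\sigma(\xi)$ is an analytic family of type (B) and $E_\sigma(\xi)-|\xi|^2$ is concave.

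For $0\le\sigma'<\sigma$, let $\Hs,\Ps$ be the field energy and momentum on $\cF_{(\sigma',\sigma]}$, and let $\vs=v1_{(\sigma',\sigma]}$. Then
\begin{equation}\label{eq:split}
H_{\sigma'}(\xi)=H_\sigma(\xi-\Ps)+\Hs+\ph(\vs)\qquad\text{on }\cF_\sigma\otimes\cF_{(\sigma',\sigma]}.
\end{equation}
This is clear for finite $\Lambda$. It survives the limit because the first two terms commute and are bounded below, while the third is infinitesimally $\Hs$-bounded. In particular $\Hs$ is $H_{\sigma'}(\xi)$-bounded uniformly in $\xi$, and $E_{\sigma'}\le E_\sigma$.

We use the Lee--Low--Pines representation of the full model. Thus $\cH=L^2(\R^3_\xi;\cF)$ and $H=\int^\oplus H(\xi)\,d\xi$, the total momentum $P$ is multiplication by $\xi$, and the position of the particle is $x=i\nabla_\xi$. We write
\[
X=H-E(P),\qquad U(t,z)=e^{-itH+iz\cdot P},\qquad\psi_t=e^{-itH}\psi .
\]
The operators $a_k$ refer to the frame of the particle. Those of the laboratory frame are $b_k=e^{-ik\cdot x}a_k$. If $|k|\le\sigma$, then $b_k$ commutes with $H_\sigma(P-\Ps)$. By \eqref{eq:split}, commutators with bosons of bounded momentum are therefore computed as in the cutoff model. In particular, for vectors in $\cD(\Hs^{1/2})$ and in the form domain of $H$, respectively, we have the pull-through formulas
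\begin{align}
a_k(H_{\sigma'}(\xi)-z)^{-1}&=(H_{\sigma'}(\xi-k)+\omega-z)^{-1}\big(a_k-v(k)(H_{\sigma'}(\xi)-z)^{-1}\big),\label{eq:pull}\\
e^{it(H+\omega)}b_ke^{-itH}&=b_k-iv(k)\int_0^te^{i\tau(H+\omega)}e^{-ik\cdot x}e^{-i\tau H}d\tau .\label{eq:pullt}
\end{align}
For $\theta\in C_0^\infty(\R^4)$, the Helffer--Sj\"ostrand formula shows that $\theta(H(\xi),\xi)$ is norm smooth in $\xi$ and that
\begin{equation}\label{eq:pullf}
a_k\,\theta(H(\xi),\xi)=\theta(H(\xi-k)+\omega,\xi)\,a_k+v(k)\,\theta'(\xi,k,\omega),
\end{equation}
where $\theta'$ is a norm smooth function on $\R^7$ with values in the bounded operators.

\subsection{Asymptotic Fields and Completeness}

Let $\cH^\pm$ be the closure of the space of those $\psi$ for which there is $c<1$ with $\|1_{|x|>c|t|}\psi_t\|=O(|t|^{-\infty})$ as $t\to\pm\infty$. For $h\in C_0^\infty(\R^3\setminus\{0\})$ put
\[
W_t(h)=e^{itH}\exp\big(b^\dagger(e^{-it\omega}h)-b(e^{-it\omega}h)\big)e^{-itH}.
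\]
For such $\psi$ we have $\|\partial_tW_t(h)\psi\|\le2\|\ip{v,e^{ik\cdot x-it\omega}h}\psi_t\|=O(|t|^{-\infty})$ by non-stationary phase. Hence the asymptotic Weyl operators
\[
W_\pm(h)=\slim_{t\to\pm\infty}W_t(h)
\]
exist on $\cH^\pm$. They leave $\cH^\pm$ invariant, since $b_k$ commutes with $x$. They form a regular representation of the Weyl relations, and $U(t,z)W_\pm(h)U(t,z)^*=W_\pm(e^{-it\omega+iz\cdot k}h)$.

By Lemma~\ref{lem:sub} below, $|\nabla E|<1$ almost everywhere, so $f_p=-v/(\omega-k\cdot\nabla E(p))\ge0$ is defined for almost all $p$. Put $f_p^\kappa=f_p1_{(\kappa,1]}$. The Bloch--Nordsieck comparison system is $\cH_\as=L^2(\R^3_p;\cF)$ with
\begin{align*}
W_\as(h)&=\slim_{\kappa\to0}W(f_p^\kappa)\,W(h)\,W(f_p^\kappa)^*,\\
U_\as(t,z)=e^{-itH_\as+iz\cdot P_\as}&=\slim_{\kappa\to0}e^{-itE(p)+iz\cdot p}\,W(f_p^\kappa)\,\Gamma(e^{-it\omega+iz\cdot k})\,W(f_p^\kappa)^* .
\end{align*}
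The second limit exists by the Weyl relations, since $\omega^{1/2}f_p^0\in L^2$. The annihilation operators of $W_\as$ are $c_k=a_k-f_p^0(k)$, and $H_\as=E(p)+\int\omega\,c_k^*c_k\,dk$. As $f^0_p\notin L^2$, every state contains infinitely many bosons.

\begin{thm}\label{thm:main}
For every $g>0$ the following holds.
\begin{enumerate}[(1)]
\item There are isometries $M_\pm:\cH_\as\to\cH^\pm$ such that, for all $h$, $(t,z)$ and $q\in\R^3$,
\begin{gather*}
W_\pm(h)M_\pm=M_\pm W_\as(h),\qquad U(t,z)M_\pm=M_\pm U_\as(t,z),\\
\slim_{t\to\pm\infty}e^{itH}e^{iq\cdot x/t}e^{-itH}M_\pm=M_\pm e^{iq\cdot\nabla E(p)}.
\end{gather*}
\item There are an open set $\cO\subset\R^3$, which contains $0$ and whose complement has measure zero, and an open set $\Delta\subset\R^4$ containing $\{(E(\xi),\xi):\xi\in\cO\}$, such that
\[
\Ran1_\Delta(H,P)=M_+\Ran1_\Delta(H_\as,P_\as)=M_-\Ran1_\Delta(H_\as,P_\as).
\]
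\end{enumerate}
\end{thm}

\begin{cor}
The scattering operator $M_+^*M_-$ is unitary on $\Ran1_\Delta(H_\as,P_\as)$. On $\Ran1_\Delta(H,P)$ the asymptotic velocity of the particle exists and has modulus less than one.
\end{cor}

\begin{rem}
The set $\Delta$ reaches arbitrarily large energies and momenta, including momenta at which the uncoupled particle is faster than light. Moreover, $\cH^\pm\ominus\Ran M_\pm$ is invariant under the asymptotic field and has no spectrum in $\Delta$. Any further species of particle is thus separated from the mass shell over $\cO$ by a gap.
\end{rem}

Complex conjugation in the variables $(\xi,K)$ commutes with $H$ and $P$ and maps $W_t(h)$ to $W_{-t}(\bar h)$. It therefore suffices to treat $M_+$.

\section{Fiber Analysis at Arbitrary Coupling}\label{sec:fiber}

In this section $\xi$ varies in a fixed ball $|\xi|\le R$. Constants may depend on $g$ and $R$. We often omit the argument $\xi$.

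\begin{lem}\label{lem:sub}
There is $\vt\in(0,1)$ such that $E(\xi-q)\ge E(\xi)-\vt|q|$ for $|\xi|\le R$ and $q\in\R^3$.
\end{lem}
\begin{proof}
Let $E$ be differentiable at $\xi$, where $|\xi|\le R+1$, and put $V=\nabla E(\xi)$, so that $|V|\le1$. Take unit vectors $\psi_j\in\Ran1(X\le1/j)$, fix $\mu>0$, and let $\psi_j'=\mu(X+\mu)^{-1}\psi_j$. Then $\|\psi_j'\|\to1$, and \eqref{eq:shift} together with $H(\xi+q)\ge E(\xi+q)$ gives $\ip{\psi'_j,u\psi'_j}\to V$. The operator $L=H(\xi-k)+\omega-E(\xi)+\mu$ is at least $\mu$. So \eqref{eq:pull} and the Cauchy--Schwarz inequality give
\[
\|a_k\psi_j\|+\|a_k\psi_j'\|\ge|v(k)|\,\|L^{-1}\psi_j'\|\ge\frac{|v(k)|\,\|\psi_j'\|^3}{\ip{\psi_j',L\psi_j'}}\longrightarrow\frac{|v(k)|}{\omega-k\cdot V+\omega^2+\mu}.
\]
Square, multiply by $\omega$ and integrate over $|k|\le1$. The left side stays bounded by \eqref{eq:split}. Letting $\mu\to0$, we obtain
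\[
4\pi g^2\int_0^1\frac{d\omega}{(1+\omega)^2-|V|^2}\le C .
\]
The integral diverges as $|V|\to1$. Hence $E$ has Lipschitz constant less than one on the ball of radius $R+1$. Since $E$ is globally $1$-Lipschitz and bounded below, the claim follows.
\end{proof}

\begin{lem}\label{lem:crude}
For $0\le\sigma'<\sigma\le1$ we have $E\le E_\sigma\le E+C\sigma$ and $\|\Hs\psi\|\le C\|(X_{\sigma'}+\sigma)\psi\|$.
\end{lem}
\begin{proof}
The operator $L=H_\sigma(\xi-\Ps)+\Hs-E(\xi)$ commutes with $\Hs$, and $L\ge(1-\vt)\Hs$ by Lemma~\ref{lem:sub}. Also $\|\ph(\vs)\psi\|\le C\sigma^{1/2}\|(\Hs+\sigma)^{1/2}\psi\|\le\frac12\|L\psi\|+C\sigma\|\psi\|$. Thus
\[
\|\Hs\psi\|+\|L\psi\|\le C\|(H_{\sigma'}-E+\sigma)\psi\|.
\]
For $\sigma'=0$ this gives $\inf\spec L\le C\sigma$, so $E_\sigma(\xi-q)+|q|\le E(\xi)+C\sigma$ for some $q$. Lemma~\ref{lem:sub} forces $|q|\le C\sigma$. The functions $E_\sigma$ are locally Lipschitz uniformly in $\sigma\le 1$, by concavity and $E\le E_\sigma\le E_1$. Both claims follow.
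\end{proof}

Let $\sigma\le\eta\le1$ and $|V|\le\frac12(1+\vt)$. We say that the \emph{velocity bound} $(\sigma,V,\eta)$ holds at $\xi$ if
\begin{equation}\label{eq:vb}
e\cdot(u-V)\le\eta\,(1+X_\sigma/\sigma)\qquad\text{for all unit vectors }e\in\R^3 .
\end{equation}
Given $0\le\sigma'<\sigma$, we then put $f=-v/(\omega-k\cdot V)$, $d=\int|\vs|f\,dk$ and
\[
D=\Hs-V\cdot\Ps+\ph(\vs)+d=\int_{\sigma'<|k|\le\sigma}(\omega-k\cdot V)\,(a_k-f(k))^*(a_k-f(k))\,dk .
\]

\begin{lem}\label{lem:two}
Assume \eqref{eq:vb} and let $0\le\sigma'<\sigma$. Then $|E_{\sigma'}-E_\sigma+d|\le C\eta\sigma$, and
\begin{equation}\label{eq:lower}
X_{\sigma'}\ge\tfrac12\min(X_\sigma,\sigma)+D-C\eta(\sigma+\Hs^2/\sigma).
\end{equation}
If $\psi$ is a normalized ground state of $H_\sigma$ and $y\in\cD(\Hs)$, then
\begin{equation}\label{eq:upper}
\ip{\psi\otimes y,X_{\sigma'}\,\psi\otimes y}\le\ip{y,(D+C\eta(\sigma+\Hs^2/\sigma))y}.
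\end{equation}
\end{lem}
\begin{proof}
Consider $H_\sigma(\xi-q)+V\cdot q-E_\sigma(\xi)$. If $|q|\le\sigma/2\eta$, it is at least $\frac12X_\sigma-\eta|q|$, by \eqref{eq:shift} and \eqref{eq:vb}. If $|q|>\sigma/2\eta$, it is at least $-C\sigma-2|q|$, by Lemma~\ref{lem:crude}. In both cases it is at least $\frac12\min(X_\sigma,\sigma)-C\eta(\sigma+|q|^2/\sigma)$. Inserting $q=\Ps$ in \eqref{eq:split} gives
\[
H_{\sigma'}\ge E_\sigma-d+\tfrac12\min(X_\sigma,\sigma)+D-C\eta(\sigma+\Hs^2/\sigma).
\]
Evaluate this on approximate ground states and use Lemma~\ref{lem:crude}. We get $E_{\sigma'}\ge E_\sigma-d-C\eta\sigma$.

In a normalized product state $\psi\otimes y$, the expectation of $H_{\sigma'}$ equals
\[
E_\sigma-d+\ip{\psi,X_\sigma\psi}+\ip{y,Dy}-\ip{\psi,(u-V)\psi}\cdot\ip{y,\Ps y}+\||\Ps|y\|^2 .
\]
Take approximate ground states $\psi$ and $y=W(f1_{(\kappa,\sigma]})\Omega$ with $\kappa\downarrow\sigma'$. Then $\|\Hs y\|\le C\sigma$, and we get $E_{\sigma'}\le E_\sigma-d+C\eta\sigma$. The two displays now imply \eqref{eq:lower} and \eqref{eq:upper}.
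\end{proof}

Call $\xi$ \emph{regular} if there are $V$ and $C$ with $E(\xi+q)\ge E(\xi)+V\cdot q-C|q|^2$ for all $q$. Then $V=\nabla E(\xi)$. The origin is regular, and so is almost every point, by Alexandrov's theorem on second derivatives of concave functions. Taking $|q|=\sigma^{1/2}$ in \eqref{eq:shift} and using Lemma~\ref{lem:crude}, we see that the velocity bound $(\sigma,V,C\sigma^{1/2})$ holds at a regular point for all small $\sigma$. From now on constants may depend on this point.

\begin{lem}\label{lem:start}
Let $\xi$ be regular. There is $\gamma>0$ such that $1(X_\sigma\le2\gamma\sigma)$ has rank one for all small $\sigma>0$.
\end{lem}
\begin{proof}
Since $v\le0$, the resolvents of $H_{\sigma,\Lambda}$ below the spectrum preserve the cone of non-negative functions of $K$. So do those of $H_\sigma$. Suppose the claim fails. Then, along a sequence $\sigma\to0$, there is a real two-dimensional space on which $X_\sigma=o(\sigma)$. It contains a vector whose positive and negative parts have equal norm. By the Beurling--Deny inequality, we obtain orthogonal unit vectors $\psi_\pm\ge0$ with $\ip{\psi_\pm,X_\sigma\psi_\pm}=o(\sigma)$. We fix a small $\tau>0$, independent of $\sigma$.

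\emph{Step 1. The space $\mathcal E=\Ran1(X_\tau\le(1-\vt)\tau/8)$ has finite dimension.} Replace $\omega$ on $\{|k|<\tau\}$ by a smooth radial function that is at least $\max(|k|,\tau/2)$. For finite $\Lambda$, the HVZ theorem for the massive model \cite{Mol05} says that the essential spectrum starts at the lowest energy of a dressed particle together with at least one free boson. So the essential spectrum of $H_{\tau,\Lambda}(\xi)$ lies above
\[
\inf\{\inf\spec H_{\tau,\Lambda}(\xi-q)+\lambda:\ \lambda\ge\max(|q|,\tau/2)\}.
\]
This bound passes to the norm resolvent limit, because the ground state energies converge locally uniformly and are bounded below. Let $\eta=C\tau^{1/2}$. The quantity $E_\tau(\xi-q)+\lambda-E_\tau(\xi)$ is at least $(1-\vt-\eta)\lambda$ if $|q|\le\tau/2\eta$, and at least $(1-\vt)\lambda-C\tau$ otherwise. For small $\tau$ it is at least $(1-\vt)\tau/4$ in both cases.

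\emph{Step 2. The soft bosons are coherent.} The vectors $\psi_\pm'=1(X_\sigma\le\sigma)\psi_\pm$ differ from $\psi_\pm$ by $o(1)$. Apply \eqref{eq:lower} and Lemma~\ref{lem:crude} to each pair of scales $\sigma<\tau_j=2^{-j}\tau$. The expectation in $\psi'_\pm$ of the corresponding operator $\frac12\min(X_{\tau_j},\tau_j)+D$ is at most $o(\sigma)+C\tau_j^{3/2}$. Dividing by $\tau_j$ and summing over $j$ yields
\[
\|1(X_\tau>(1-\vt)\tau/8)\psi_\pm'\|^2+\int_{\sigma<|k|\le\tau}\|(a_k-f(k))\psi_\pm'\|^2dk\le o(1)+C\tau^{1/2}.
\]
Thus $\|\psi_\pm-y_\pm\otimes\epsilon\|\le o(1)+C\tau^{1/4}$, with unit vectors $y_\pm\in\mathcal E$ and $\epsilon=W(f1_{(\sigma,\tau]})\Omega>0$. Regard $\psi_\pm$ as $\cF_\tau$-valued functions of the soft configuration $K$. Under the probability measure with density $\epsilon(K)^2$, the energy of $K$ has mean at most $C\tau$. If $\tau$ is small, then with probability at least $\frac12$ this energy is at most $1$ and both vectors $\psi_\pm(K)/\epsilon(K)$ lie in
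\[
\mathcal C=\{y\in\cF_\tau:\ y\ge0,\ \|y-y'\|\le\tfrac12\text{ for a unit vector }y'\in\mathcal E\}.
\]
The set $\mathcal C$ is weakly compact and does not contain $0$.

\emph{Step 3. Positivity.} Let $\mu=1-E(0)$ and $R_p=(H_\tau(p)+\mu+1)^{-1}$. The vector $z=R_p\Omega$ has a positive vacuum component, and $a_kz=|v(k)|R'z$ by \eqref{eq:pull}, where $R'$ is another positivity preserving resolvent. We have $R'z>0$ almost everywhere on $\{z>0\}$, because $\ip{1_Az,R'z}\ge\ip{1_Az,R'1_Az}>0$ whenever $1_Az\ne0$. By induction on the boson number, $z>0$ almost everywhere. By compactness, $\ip{y,R_p\Omega}\ge c>0$ for $y\in\mathcal C$ and $|p-\xi|\le1$.

In the order given by the cone, $(H_\sigma+\mu)^{-1}$ dominates $(H_\tau(\xi-\Ps)+\Hs+\mu)^{-1}$, and $R_p^2$ dominates $R_p|\Omega\rangle\langle\Omega|R_p$. With Step 2 this gives $\ip{\psi_+,(H_\sigma+\mu)^{-2}\psi_-}\ge c^2/2$. But the left side tends to zero, since $\psi_\pm$ are orthogonal approximate ground states.
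\end{proof}

The next proposition extends this information from a regular point to a neighborhood. We define $\cO$ as the union of the balls $\cU$ that it provides.

\begin{prop}\label{prop:static}
Every regular point has an open ball $\cU$ around it and a number $0<\gamma\le(1-\vt)/4$ such that the following holds for $\xi,\xi'\in\cU$ and all small $\sigma>0$, with uniform constants.
\begin{enumerate}[(1)]
\item $|E(\xi+q)-E(\xi)-\nabla E(\xi)\cdot q|\le C|q|^{3/2}$, so $\nabla E$ is $\frac12$-H\"older on $\cU$. The bound \eqref{eq:vb} holds with $V=\nabla E(\xi)$ and $\eta=C\sigma^{1/3}$. It also holds on $\cF$ with $X$ in place of $X_\sigma$.
\item $1(X_\sigma\le\gamma\sigma)$ has rank one. The normalized non-negative ground state $\phi_\sigma(\xi)$ satisfies $\|\phi_\sigma(\xi)-\phi_\sigma(\xi')\|\le C\sigma^{-2/3}|\xi-\xi'|$.
\item $\|\phi_\kappa(\xi)-\phi_\sigma(\xi)\otimes W(f_\xi1_{(\kappa,\sigma]})\Omega\|\le C\sigma^{1/6}$ for $0<\kappa<\sigma$.
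\item Let $Q=|\phi_\sigma\rangle\langle\phi_\sigma|\otimes1$, and form $D$ with $\sigma'=0$ and $V=\nabla E(\xi)$. For unit vectors $\psi\in\Ran1(X\le\gamma\sigma/4)$,
\[
\|Q^\perp\psi\|^2\le C\sigma^{1/6},\qquad|\ip{\psi,(X-D)\psi}|\le C\sigma^{7/6}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Take $\gamma\le(1-\vt)/4$ from Lemma~\ref{lem:start}, and then a small $\rho>0$. Consider the following statement at a point $\xi$:
\begin{quote}
$(*)$\quad $1(X_\sigma\le\gamma\sigma)$ has rank one, and \eqref{eq:vb} holds with $V=V_\sigma:=\ip{\phi_\sigma,u\phi_\sigma}$ and some $\eta\in[\sigma^{1/2},\rho^3]$.
\end{quote}
By Lemma~\ref{lem:start} and continuity in $\xi$, it holds on a ball $\cU$ at some small scale $\sigma_0$, with $\eta_0=C\sigma_0^{1/2}$. We show that $(*)$ passes from $(\sigma,\eta)$ to $(\sigma',\eta')=(r\sigma,r^{1/3}\eta)$ for any $r\in[\rho^2,\rho]$, with $|V_{\sigma'}-V_\sigma|\le\eta'$. The total change of $V$ is then $O(\eta_0)$, so $|V|\le\frac12(1+\vt)$ persists.

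\emph{The gap.} Let $Q'$ project onto $\phi_\sigma\otimes W(f1_{(\sigma',\sigma]})\Omega$. Then $\frac12\min(X_\sigma,\sigma)+D\ge2\gamma\sigma'(1-Q')$. For unit vectors $\psi\in\Ran1(X_{\sigma'}\le\gamma\sigma')$, \eqref{eq:lower} and Lemma~\ref{lem:crude} give
\[
2\gamma\sigma'\|(1-Q')\psi\|^2\le\gamma\sigma'+C\eta\sigma<2\gamma\sigma'.
\]
So $Q'$ is injective on this range, which is therefore one-dimensional.

\emph{The velocity.} Let $|q|=2\sigma'/\eta'=2r^{2/3}\sigma/\eta$. Then $|q|\le\eta$ and $|q|^2\le4r^{1/3}\sigma'$. The form $u-V$ has expectation zero in $\phi_\sigma$. Hence \eqref{eq:vb} and the gap imply
\[
|\ip{\psi,q\cdot(u-V)\psi}|\le C\eta|q|\big(\sigma^{-1/2}\|\psi\|\|X_\sigma^{1/2}\psi\|+\sigma^{-1}\|X_\sigma^{1/2}\psi\|^2\big).
\]
For small $\rho$ we obtain
\[
H_\sigma(\xi+q)-E_\sigma(\xi)-V\cdot q\ge\tfrac12X_\sigma(\xi)-C\eta^2|q|^2/\sigma=\tfrac12X_\sigma(\xi)-4Cr^{1/3}\sigma' .
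\]
Also $E_\sigma(\xi+q)\le E_\sigma(\xi)+V\cdot q+|q|^2$. Thus $X_\sigma(\xi)\le2X_\sigma(\xi+q)+C\sigma$, and the velocity bound $(\sigma,V,C\eta)$ holds at $\xi+q$. We apply Lemma~\ref{lem:two} at $\xi$ and at $\xi+q$, with the same $V$ and hence the same $d$. This gives
\[
E_{\sigma'}(\xi+q)-E_{\sigma'}(\xi)-V\cdot q-|q|^2\ge-Cr^{1/3}\sigma'-C\eta\sigma\ge-\sigma'.
\]
By \eqref{eq:shift}, $e\cdot(u-V)\le\frac12\eta'(1+X_{\sigma'}/\sigma')$ for all unit vectors $e$. So $|V_{\sigma'}-V|\le\eta'/2$, and $(*)$ holds at the new scale.

We conclude that $(*)$ holds on $\cU$ for all $\sigma\le\rho\sigma_0$, with $\eta=C\sigma^{1/3}$. By \eqref{eq:shift} and Lemma~\ref{lem:crude}, $|E(\xi+q)-E(\xi)-V_\sigma\cdot q|\le C\sigma$ for $|q|\le\sigma/\eta$. Comparing neighboring scales, we see that $V_\sigma$ converges at rate $\sigma^{1/3}$. This proves the first claim of (1) for small $q$, and for large $q$ it is trivial. The velocity bounds in (1) follow from it by taking $|q|=\sigma^{2/3}$ in \eqref{eq:shift}.

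Part (2) follows from $\nabla\phi_\sigma=-X_\sigma^{-1}(u-V_\sigma)\phi_\sigma$. For $\kappa\ge\sigma/2$, part (3) follows by evaluating \eqref{eq:lower} in $\phi_\kappa$, the phase being fixed by positivity. The general case follows by summing over dyadic scales.

For (4), put $L=X-\frac12\gamma\sigma Q^\perp-D+C\eta(\sigma+\Hs^2/\sigma)$, so that $L\ge0$ by \eqref{eq:lower}. Lemma~\ref{lem:crude} and \eqref{eq:upper} give $\ip{\psi,L\psi}\le C\sigma$ and $\ip{Q\psi,LQ\psi}\le C\eta\sigma$. By the Cauchy--Schwarz inequality for $L$,
\begin{equation}\label{eq:QX}
\ip{Q\psi,X\psi}=\ip{Q\psi,DQ\psi}+O(\eta^{1/2}\sigma).
\end{equation}
Subtracting this from $\ip{\psi,L\psi}\ge0$ yields
\[
\tfrac12\gamma\sigma\|Q^\perp\psi\|^2\le\re\ip{Q^\perp\psi,Q^\perp X\psi}+C\eta^{1/2}\sigma\le\tfrac14\gamma\sigma\mu^2+C\eta^{1/2}\sigma,
\]
where $\mu=\|Q^\perp1(X\le\gamma\sigma/4)\|$. Taking the supremum over $\psi$ gives $\mu^2\le C\eta^{1/2}$. Now \eqref{eq:QX} implies $\ip{\psi,X\psi}\le\ip{\psi,D\psi}+C\eta^{1/2}\sigma$. The opposite inequality is \eqref{eq:lower}.
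\end{proof}

\section{Relaxation to the Mass Shell}\label{sec:relax}

From now on we fix $\xi_0\in\cO$ and a ball $\cU\ni\xi_0$ as in Proposition~\ref{prop:static}. We also fix an even $w\in C_0^\infty((-2,2);[0,1])$ with $w=1$ on $[-1,1]$, and write $w_\kappa=w(\omega/\kappa)$ and $w_*=w_{1/2}$. All estimates below remain valid if $\cH$ is tensored with an auxiliary Hilbert space, and we use this without comment.

\subsection{The Light Cone}

\begin{lem}\label{lem:cone}
There are $\delta_0>0$, $\vt_1\in(\vt,1)$ and $\theta\in C_0^\infty(\R^4;[0,1])$ with the following properties. The operator $\chi(\xi)=\theta(H(\xi),\xi)$ equals one on $\Ran1(X(\xi)\le\delta_0)$ if $|\xi-\xi_0|\le\delta_0$. Further, $G_t(\xi)=\chi(\xi)e^{itH(\xi)}$ satisfies
\begin{equation}\label{eq:nsp}
\Big\|\int_\R e^{i\omega s}\zeta(\omega/\kappa)\,G_t(\xi-\omega n)\,d\omega\Big\|\le C_{\zeta,j}\,\kappa\,(1+\kappa|s|)^{-j}\qquad\text{for }|s|\ge\vt_1|t|,
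\end{equation}
for all $\zeta\in C_0^\infty(\R)$, $j\in\mathbb N$, $0<\kappa\le1$, $\xi\in\R^3$ and unit vectors $n$.
\end{lem}
\begin{proof}
Let $l(\xi)=E(\xi_0)+\nabla E(\xi_0)\cdot(\xi-\xi_0)$ and $L(\xi)=H(\xi)-l(\xi)$. Choose a real $F\in C_0^\infty(\R)$ with $F(y)=y$ on $[-4,4]$, and put
\[
\widetilde H(\xi)=l(\xi)+\delta_0\,w\big(|\xi-\xi_0|/\delta_0^{2/3}\big)F(L(\xi)/\delta_0),\qquad
\chi(\xi)=w(|\xi-\xi_0|/\delta_0)\,w(L(\xi)/2\delta_0).
\]
For small $\delta_0$, $\chi$ has the stated property and $G_t=\chi e^{it\widetilde H}$. If $|\xi-\xi_0|\le2\delta_0^{2/3}$, then Proposition~\ref{prop:static}(1) gives $|L-X|\le C\delta_0$ and $e\cdot\nabla L\le C\delta_0^{1/3}(1+X/\delta_0)$ for unit vectors $e$. Differentiating the Helffer--Sj\"ostrand formula, we find $\|e\cdot\nabla(\widetilde H-l)\|\le C\delta_0^{1/3}$, with $C$ independent of $\delta_0$. Fix $\delta_0$ and $\vt_1$ with $\vt+C\delta_0^{1/3}<\vt_1<1$ and apply Lemma~\ref{lem:app}.
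\end{proof}

We shall also use the case $\kappa=1$ in the following form. The operator $G_t(P)$ is a convolution in $x$. Multiplication by $G_t(P-\omega n)$ is a convolution in the variable $s$ dual to $\omega$. In both cases, displacements by more than $d\ge\max(1,\vt_1|t|)$ contribute $O(d^{-\infty})$ in norm. In particular,
\[
\cH(\delta):=\Ran1\big(|P-\xi_0|\le\delta_0/2,\ X\le\delta\big)\subset\cH^+\cap\cH^-\qquad\text{for }\delta\le\delta_0 .
\]
The number $\delta_0$ stays fixed. In what follows $\delta$ is sufficiently small, and constants $C$ do not depend on $\delta$.

\subsection{Incoming and Outgoing Energy}

We describe the field by amplitudes in $L^2(\R\times S^2,d\omega\,dn;\cH)$. For $k=\omega n$ and $\omega>0$ put
\[
B_t\Psi=\omega^{3/2}e^{it(H+\omega)}b_k\Psi_t,\qquad A_t\Psi=e^{ik\cdot x}B_t\Psi=e^{it(H(P-k)+\omega)}A_0\Psi_t,
\]
and extend by zero to $\omega<0$. The squared norm of either amplitude is the field energy of $\Psi_t$. We let $s=i\partial_\omega$, which becomes a multiplication operator after the transformation $\alpha\mapsto\int e^{i\omega s}\alpha\,d\omega$. For $A_0$ it is the position of a boson along its direction of motion, measured from the particle. For $B_0$ it is measured from the origin. Multiplication by $e^{-i\omega t}$ increases $s$ by $t$.

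On amplitudes with total momentum in $\cU$ we also use the equivalent norm
\[
\|\alpha\|_V^2=\ip{\alpha,(1-n\cdot V)\alpha},\qquad V:=\nabla E(P).
\]
Its weight commutes with $s$.

For $\Psi\in\cH(\delta)$, the amplitudes $B_t\Psi$ are bounded. The squares of the generators of $W_t$, applied to $\Psi$, are bounded in $t$ by \eqref{eq:split}, so the generators converge on $\Psi$. Hence $B_t\Psi$ converges weakly as $t\to\pm\infty$ to $B_\pm\Psi=\omega^{3/2}b_{\pm,k}\Psi$, where $b_{\pm,k}$ are the annihilation operators of $W_\pm$. We put $A_\pm=e^{ik\cdot x}B_\pm$. The maps $A_\pm$ commute with functions of $P$, and
\begin{equation}\label{eq:cov}
B_\pm\Psi_t=e^{-it(H+\omega)}B_\pm\Psi .
\end{equation}

Let $\cK_\kappa\subset\cH^+$ be the space of vectors without outgoing bosons of frequency above $\kappa>0$, and let $\Pi_\kappa$ be the orthogonal projection of $\cH$ onto it. Let $Y_\kappa:\cK_\kappa\otimes\cF_\kappa\to\cH^+$ be the isometry with $Y_\kappa(\psi\otimes W(h)\Omega)=W_+(h)\psi$. Since $\|B_+\Psi\|<\infty$, its range contains $\cH(\delta)$, see Appendix~\ref{app:ccr}. By translation covariance, $X$ is transformed by $Y_\kappa$ into
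\begin{equation}\label{eq:Xdec}
X\otimes1+d\Gamma(\omega)+E(P-\Pf)-E(P),
\end{equation}
where $d\Gamma(\omega)$ and $\Pf$ act on the second factor and $P$ is the total momentum. By Lemma~\ref{lem:sub}, the last three terms together lie between $(1-\vt)d\Gamma(\omega)$ and $2d\Gamma(\omega)$. It follows that, for $\Psi\in\cH(\delta)$, the amplitude $A_+\Psi$ vanishes for $\omega>\delta/(1-\vt)$ and satisfies $\chi(P-k)A_+\Psi=A_+\Psi$. The same holds for $A_-$. Inserting Proposition~\ref{prop:static}(1) into \eqref{eq:Xdec} and letting $\kappa\to0$, we get
\begin{equation}\label{eq:sum1}
\|A_+\Psi\|_V^2\le\ip{\Psi,X\Psi}+C\delta^{3/2}\|\Psi\|^2 .
\end{equation}

We compare $A_\pm$ with the time zero amplitude from which the cloud is subtracted,
\[
\widetilde A\Psi=\omega^{3/2}(a_k-f_P(k))\Psi=A_0\Psi-g(1-n\cdot V)^{-1}1_{\omega>0}\Psi .
\]
For $\Psi\in\cH(\delta)$ put $\alpha=w_{4\delta/\gamma}\widetilde A\Psi$. Lemma~\ref{lem:crude} and Proposition~\ref{prop:static}(4) give
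\begin{equation}\label{eq:sum2}
\|\alpha\|\le C\delta^{1/2}\|\Psi\|,\qquad\ip{\Psi,X\Psi}\le\|\alpha\|_V^2+C\delta^{7/6}\|\Psi\|^2 .
\end{equation}

\begin{prop}\label{prop:enss}
For $\Psi\in\cH(\delta)$, $S\ge0$ and $t\ge1$,
\begin{align}
\|1_{\pm s\ge-S}(A_\pm\Psi-\alpha)\|&\le C\delta^{7/12}(1+\delta S)^4\|\Psi\|,\label{eq:enss}\\
\|1_{\pm s\ge0}(A_\pm\Psi-w_*\chi(P-k)A_{\pm t}\Psi)\|&\le Ct^{-1/2}\|\Psi\|.\label{eq:tail}
\end{align}
\end{prop}
\begin{proof}
We treat the upper sign, with $\|\Psi\|=1$. Put $\sigma=4\delta/\gamma$, $\lambda=\omega-k\cdot V$ and
\[
\Xi_\tau=e^{i\tau(H(P-k)+\omega)}e^{-i\tau H}-e^{i\tau\lambda}.
\]
We first claim that, for $|k|\le2\sigma$ and any $\Phi$ in the form domain with momentum in $\cU$,
\begin{equation}\label{eq:Xi}
\|\Xi_\tau\Phi\|^2\le C\delta^{1/3}|k||\tau|\,\ip{\Phi,(1+X/\delta)\Phi}.
\end{equation}
Indeed, $\|\Xi_\tau\Phi\|=\|(e^{-i\tau L}-e^{-i\tau X})\Phi\|$ with $L=X-k\cdot(u-V)+|k|^2$. By Proposition~\ref{prop:static}(1), $\pm(L-X)\le C\delta^{1/3}|k|(1+X/\delta)$. So the forms $L+\delta$ and $X+\delta$ are comparable, and \eqref{eq:Xi} follows by differentiating $\ip{e^{-i\tau L}\Phi,e^{-i\tau X}\Phi}$.

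By \eqref{eq:pullt},
\[
A_t\Psi=\widetilde A\Psi+ig\omega\int_0^t\Xi_\tau\Psi\,d\tau+g(1-n\cdot V)^{-1}e^{it\lambda}\Psi\qquad(\omega>0).
\]
Multiply by $w_\sigma\chi(P-k)$ and take the weak limit. The last term disappears, and
\[
A_+\Psi-\chi(P-k)\alpha=\wlim_{t\to\infty}\ ig\,\omega1_{\omega>0}w_\sigma\int_0^t\chi(P-k)\Xi_\tau\Psi\,d\tau .
\]
Since $\Psi=\chi(P)\Psi$, formula \eqref{eq:pullf} gives $\|(1-\chi(P-k))a_k\Psi\|\le C(\omega\|a_k\Psi\|+|v(k)|)$. Also $\|(1-\chi(P-k))\Psi\|\le C\omega$. Hence $\|(1-\chi(P-k))\alpha\|\le C\delta^{3/2}$.

Decompose $1_{\omega>0}w_\sigma$ into the smooth pieces $\zeta_\kappa=1_{\omega>0}(w_\kappa-w_{\kappa/2})$, where $\kappa=2^{-j}\sigma$, and let
\[
F_{\kappa,\tau}(s,n)=\int e^{i\omega s}\,\omega\,\zeta_\kappa\,\chi(P-k)\,\Xi_\tau\Psi\,d\omega .
\]
By \eqref{eq:Xi}, $\|F_{\kappa,\tau}\|\le C\kappa^2\delta^{1/6}(\kappa\tau)^{1/2}$. Suppose that $s\ge-S$ and $\tau+|s|\ge CS$ with a large $C$. Then $s+(1-\vt_1)\tau\ge c(\tau+|s|)$. So \eqref{eq:nsp} applies to both terms of $\Xi_\tau$, to the second with $t=0$, and gives $\|F_{\kappa,\tau}\|\le C_j\kappa^2(1+\kappa(\tau+|s|))^{-j}$. In this region we take the geometric mean of the two bounds, and elsewhere we use the first. For all $s\ge-S$ and $\tau\ge0$ this gives
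\[
\|F_{\kappa,\tau}(s,n)\|\le C\kappa^2\delta^{1/12}(1+\kappa S)^4(1+\kappa(\tau+|s|))^{-3}.
\]
Integrating over $\tau$ and taking the $L^2$-norm in $s$ yields $C\kappa^{1/2}\delta^{1/12}(1+\kappa S)^4$. The sum over $\kappa$ gives \eqref{eq:enss}.

For \eqref{eq:tail} we use \eqref{eq:pullt} on $[t,\infty)$ and the bound \eqref{eq:nsp} alone. The dyadic scale $\kappa\le\frac12$ contributes at most $C\kappa^{1/2}(1+\kappa t)^{-1}$, and the sum is at most $Ct^{-1/2}$.
\end{proof}

Define
\[
\Out(\Psi)=\|1_{s<0}A_+\Psi\|_V,\qquad\In(\Psi)=\|1_{s<0}A_-\Psi\|_V .
\]
Their squares measure the energy that is still to leave the particle and the energy that is still to reach it.

\begin{lem}\label{lem:balance}
For $\Psi\in\cH(\delta)$ and $t\ge1$,
\begin{align}
\Out(\Psi)&\le\In(\Psi)+C\delta^{13/24}\|\Psi\|,\label{eq:outin}\\
\In(\Psi_t)&\le C\|1_{s\le-(1-\vt_1)t}\,w_*A_0\Psi\|+Ct^{-1/2}\|\Psi\|,\label{eq:in}\\
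\|X^{1/2}\Psi\|&\le C\|B_+\Psi\|.\label{eq:coerc}
\end{align}
\end{lem}
\begin{proof}
Let $\|\Psi\|=1$. By \eqref{eq:sum1}, \eqref{eq:sum2} and \eqref{eq:enss} with $S=0$,
\[
\Out(\Psi)^2=\|A_+\Psi\|_V^2-\|1_{s\ge0}A_+\Psi\|_V^2\le\|\alpha\|_V^2-\|1_{s\ge0}\alpha\|_V^2+C\delta^{13/12}=\|1_{s<0}\alpha\|_V^2+C\delta^{13/12}.
\]
The lower sign in \eqref{eq:enss} now gives \eqref{eq:outin}.

Next, $\chi(P-k)A_{-t}\Psi_t=e^{-it\omega}G_{-t}(P-k)A_0\Psi$. The operator in front of $A_0\Psi$ increases $s$ by at least $(1-\vt_1)t$, up to $O(t^{-\infty})$. So \eqref{eq:in} follows from \eqref{eq:tail}.

The form $\|B_+\Psi\|^2$ is invariant under $U(t,z)$. It therefore suffices to prove \eqref{eq:coerc} for vectors with $\delta/2<X\le\delta$, uniformly in $\delta$. By \eqref{eq:sum2} and \eqref{eq:enss},
\[
\|X^{1/2}\Psi\|\le C\|B_+\Psi\|+\In(\Psi)+C\delta^{7/12}.
\]
The last term is absorbed on the left. Replace $\Psi$ by $\Psi_t$ and note that $\In(\Psi_t)\to0$ by \eqref{eq:in}.
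\end{proof}

We now fix $\eps=10^{-5}$ and introduce a large parameter $T$. Terms of size $O(T^{-\infty})$ are called \emph{negligible}. Constants hidden in $O(\cdot)$ may depend on the states considered and on $\delta$, but the constants $C$ and $L_j$ may not. A bounded family of vectors $\Psi\in\cH(\delta)$, indexed by $T$, is \emph{localized at scale $T$} if
\begin{equation}\label{eq:loc}
1_{|x|>T}\Psi\ \text{ is negligible},\qquad\|1_{|s|>S}\,w_*A_0\Psi\|=O(S^{-1/2})\quad\text{for }T\le S\le T^2 .
\end{equation}
With $\Hs$ the field energy on $\cF_{(0,1]}$, we have
\begin{equation}\label{eq:interp}
\|1_Z(x)\,w_*A_0\Phi\|^2\le\|1_Z(x)\Phi\|\,\|\Hs\Phi\|\qquad\text{for }Z\subset\R^3 .
\end{equation}
So localization in $x$ passes from a state of bounded energy to its amplitude.

\begin{lem}\label{lem:late}
There is $L_0$ such that every family $\Psi\in\cH(\delta)$ that is localized at scale $T$ satisfies
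\[
\|1_{s<-L_0T}B_+\Psi\|\le C\delta^{1/24}\|X^{1/2}\Psi\|+O(T^{-1/2+\eps}).
\]
\end{lem}
\begin{proof}
Let $t=T+T/(1-\vt_1)$. By \eqref{eq:in} and \eqref{eq:loc}, $\In(\Psi_{t+\tau})=O(T^{-1/2})$ for $|\tau|\le T$. Decompose $\Psi_t$ into the pieces $(w(X/\delta')-w(2X/\delta'))\Psi_t$ with $\delta'=2^{-j}\delta\ge T^{-1+\eps}$, and a remainder. By \eqref{eq:sum1}, the remainder has $\Out=O(T^{-1/2+\eps/2})$.

Up to a negligible error, each of the $O(\log T)$ pieces is a superposition of the vectors $e^{i\tau E(P)}\Psi_{t+\tau}$, $|\tau|\le T$, with bounded total weight. The factor $e^{i\tau E(P)}$ does not change $\In$, so each piece has $\In=O(T^{-1/2})$. Its norm is at most $C\delta'^{-1/2}\|X^{1/2}\Psi\|$. Applying \eqref{eq:outin} to each piece and summing gives
\[
\Out(\Psi_t)\le C\delta^{1/24}\|X^{1/2}\Psi\|+O(T^{-1/2+\eps}).
\]

It remains to pass to the laboratory frame. By \eqref{eq:tail},
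\[
1_{s\ge0}A_+\Psi_t=1_{s\ge0}\,e^{it\omega}G_t(P-k)\,w_*A_0\Psi_{2t}+O(T^{-1/2}).
\]
By Lemma~\ref{lem:cone} and \eqref{eq:interp}, the main term is supported in $|x|\le4t$ up to a negligible error. Multiplication by $e^{-ik\cdot x}$ shifts $s$ by $n\cdot x$. Hence $\|1_{s<-4t}B_+\Psi_t\|\le C\Out(\Psi_t)+O(T^{-1/2})$. By \eqref{eq:cov} the left side equals $\|1_{s<-5t}B_+\Psi\|$.
\end{proof}

\subsection{Removing the Early Radiation}

Let $\delta_1>0$ be a small number, to be fixed in the proof of Proposition~\ref{prop:relax}, and put
\[
\Delta(\xi_0)=\{(\lambda,\xi):\ |\xi-\xi_0|<\delta_1,\ \lambda<E(\xi)+\delta_1\}.
\]
We call $\psi$ \emph{smooth} if $\psi=\theta(H,P)\psi'$, where $\theta\in C_0^\infty(\Delta(\xi_0))$ and $\psi'$ has finitely many bosons and smooth wave functions, compactly supported in $\xi\in\R^3$ and $k_j\in\R^3\setminus\{0\}$. Smooth vectors are dense in $\Ran1_{\Delta(\xi_0)}(H,P)$. Put $\vt_2=\frac12(1+\vt_1)$.

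\begin{lem}\label{lem:smooth}
Let $\psi$ be smooth. Then $\|1_{|x|>d}\psi_\tau\|=O(d^{-\infty})$ for $d\ge\max(1,\vt_2|\tau|)$. Moreover, for $t\ge1$:
\begin{enumerate}[(1)]
\item $\|(B_t\psi)(\omega,n)\|=O(\omega t)$ for $0<\omega\le1$;
\item $\|1_{|s|>S}\,w_*B_t\psi\|=O(S^{-1/2})$ for $S\ge4t$;
\item $\|1_{s\ge-(1-\vt_2)t/2}\,(B_+\psi-w_*B_t\psi)\|=O(t^{-1/2})$.
\end{enumerate}
\end{lem}
\begin{proof}
The function $\xi\mapsto\psi(\xi)$ is smooth with compact support, so the first claim follows from Lemma~\ref{lem:cone}. By \eqref{eq:pullf}, $B_0\psi$ is smooth in $\omega\ge0$ and of size $O(\omega)$. Thus $w_*B_0\psi\in\cD(s)$, and (1) follows from \eqref{eq:pullt}.

Let $q$ be the transform of $\omega1_{\omega>0}w_*$. Then $|q(s)|\le C(1+|s|)^{-2}$, and the transform of $w_*(B_{t'}-B_t)\psi$ is
\[
ig\int_t^{t'}e^{i\tau H}q(s+\tau-n\cdot x)\,\psi_\tau\,d\tau .
\]
For (2) we integrate over $[0,t]$. Since $q\in L^2$, the part with $|x|>S/2$ is $O(S^{-\infty})$. The rest is $O(t/s^2)$ for $|s|>S$. For (3) we integrate over $[t,\infty)$. The part with $|x|>\vt_2\tau$ is $O(t^{-\infty})$. In the rest, $s+\tau-n\cdot x\ge c(|s|+\tau)$, so the integral is $O((|s|+t)^{-1})$.
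\end{proof}

\begin{prop}\label{prop:relax}
Let $\delta_1$ be small enough and let $\psi$ be smooth. For large $T$ there are an auxiliary Hilbert space $\cF(\fk)$ and a vector $\Psi^T\in\cH(C\delta_1)\otimes\cF(\fk)$, with momentum in $|\xi-\xi_0|\le\delta_0/8$, such that:
\begin{enumerate}[(1)]
\item $\|(\Pi\otimes1)\Psi^T\|=\|\Pi\psi\|$ for every projection $\Pi$ on $\cH^+$ commuting with $H$ and all $W_+(h)$;
\item $\Psi^T$ is localized at scale $L_2T$, for a constant $L_2$;
\item the probability in $\Psi^T$ of a boson with $|k|\le T^{-1-\eps}$ tends to zero as $T\to\infty$;
\item $\ip{\Psi^T,X\Psi^T}=O(T^{-1+3\eps})$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1. The early modes.} Let $\kappa=T^{-1+\eps}$. Choose a real $\varrho\in C_0^\infty((-1,1))$ with $\sum_{j\in\mathbb Z}\varrho(y-j)^2=1$, and put
\[
e_{jl}(\omega)=(2\kappa)^{-1/2}\varrho(\omega/\kappa-j)\,e^{-i\pi l\omega/\kappa},\qquad\text{so that}\quad\sum_{l\in\mathbb Z}|e_{jl}\rangle\langle e_{jl}|=\varrho(\omega/\kappa-j)^2 .
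\]
The transform of $e_{jl}$ is centered at $s=\pi l/\kappa$ and decays rapidly on the scale $T^{1-\eps}$. Let $\Pi'$ project onto finitely many spherical harmonics, so many that $\|(1-\Pi')B_+\psi\|\le1/T$. Identify $L^2(\R^3)$ with $L^2(\R_+)\otimes L^2(S^2)$ by $h\mapsto\omega h$, and define
\[
F=\sum_{2\le j\le1/(4\kappa)}\ \sum_{|\pi l/\kappa|\le2T}|e_{jl}\rangle\langle e_{jl}|\otimes\Pi',\qquad\zeta=\sum_{2\le j\le1/(4\kappa)}\varrho(\omega/\kappa-j)^2 .
\]
Then $0\le F\le1$, and $\fk=\Ran F$ is a finite-dimensional space of smooth functions supported in $\kappa<|k|<\frac12$. The operator $F$ changes frequencies by at most a factor $3$, and only neighboring blocks $j$ overlap. So $\widetilde F=\omega^{1/2}F\omega^{-1/2}$ is bounded uniformly in $T$. By the decay of the wave packets,
\begin{equation}\label{eq:F}
1_{|s|>3T}\widetilde F\quad\text{and}\quad(\widetilde F-\zeta\Pi')1_{|s|\le T}\quad\text{are negligible.}
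\end{equation}

\emph{Step 2. The state $\Psi^T$.} Let $R:\cF(\fk)\to\cF(\fk)\otimes\cF(\fk)$ be the second quantization of the isometry $h\mapsto(1-F)h\oplus(2F-F^2)^{1/2}h$. Through the representations $W_t$ and $W_+$ it induces isometries $R_t:\cH\to\cH\otimes\cF(\fk)$ and $R_+:\cH^+\to\cH^+\otimes\cF(\fk)$. We have $R_t\to R_+$ strongly on $\cH^+$, see Appendix~\ref{app:ccr}, and
\begin{equation}\label{eq:BR}
B_tR_t=R_t(1-\widetilde F)B_t,\qquad B_+R_+=R_+(1-\widetilde F)B_+ .
\end{equation}
Put $L_1=6/(1-\vt_2)$, $t=L_1T$ and $\Psi^T=e^{-itH}R_+\psi$. Then (1) holds.

In the representation given by $Y_\kappa$, the vector $\psi$ has $X\otimes1\le\delta_1$ and boson energy at most $\delta_1/(1-\vt)$. The map $R_+$ acts only on the second factor, and it at most triples the boson energy. By \eqref{eq:Xdec}, $\Psi^T$ is supported in $X\le C\delta_1$ and $|P-\xi_0|\le C\delta_1$.

\emph{Step 3. Localization.} The difference $(\ph(h)\otimes1)R-R\ph(h)$ is a field operator applied after $R$, and its argument has norm $(2\ip{h,Fh})^{1/2}$. Hence
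\[
\|(R_+-R_t)\psi\|\le C\int_t^\infty\Big\|\,\|F^{1/2}e^{i\tau\omega-ik\cdot x}v\|\,(1+\Hs/\kappa)^{1/2}\psi_\tau\Big\|\,d\tau ,
\]
with $\Hs$ as in \eqref{eq:interp}. If $|x|\le\vt_2\tau$, then $\tau-n\cdot x\ge(1-\vt_2)\tau\ge6T$. There the inner norm is $O(\tau^{-\infty})$, because $\kappa\tau\ge\tau^\eps$. The region $|x|>\vt_2\tau$ contributes $O(\tau^{-\infty})$ by Lemma~\ref{lem:smooth}. So $\Psi^T-e^{-itH}R_t\psi$ is negligible. Both vectors have $\Hs$-norm $O(T)$, so by \eqref{eq:interp} the amplitude $w_*A_0$ of their difference is negligible too.

The operator $e^{-itH}R_te^{itH}$ commutes with $x$ and does not act on frequencies below $\kappa$. Thus $\Psi^T$ is supported in $|x|\le t$ up to a negligible error. By Lemma~\ref{lem:smooth}(1), the expected number of bosons with $|k|\le T^{-1-\eps}$ in $\psi_t$ is $O(T^{-2\eps})$, which proves (3). By \eqref{eq:BR},
\[
w_*A_0\,e^{-itH}R_t\psi=e^{ik\cdot x}e^{-it(H+\omega)}R_t(1-\widetilde F)\,w_*B_t\psi .
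\]
The two exponentials shift $s$ by at most $2t$, up to a negligible error. So (2) follows from Lemma~\ref{lem:smooth}(2) and \eqref{eq:F}, with $L_2=16L_1$.

\emph{Step 4. The remaining energy.} Let $\ell(T)=\|1_{s<-T}B_+\psi\|$. Parts (2) and (3) of Lemma~\ref{lem:smooth}, at time $T/4$, give $\|1_{s>T}B_+\psi\|=O(T^{-1/2})$. By \eqref{eq:coerc}, \eqref{eq:BR} and \eqref{eq:F},
\[
\|X^{1/2}\Psi^T\|\le C\|(1-\widetilde F)B_+\psi\|\le C\|(1-\zeta)B_+\psi\|+C\ell(T)+O(T^{-1/2}).
\]
On the support of $B_+\psi$ we have $1-\zeta=\zeta_0:=\sum_{|j|\le1}\varrho(\omega/\kappa-j)^2$. Up to a negligible error, $\zeta_0$ shifts $s$ by less than $T$. Splitting at $s=-2T$ and using parts (3) and (1) of Lemma~\ref{lem:smooth}, we get
\[
\|\zeta_0B_+\psi\|\le\ell(T)+\|\zeta_0B_t\psi\|+O(T^{-1/2})=\ell(T)+O(\kappa^{3/2}T).
\]
Therefore
\begin{equation}\label{eq:Xell}
\|X^{1/2}\Psi^T\|\le C\ell(T)+O(T^{-1/2+3\eps/2}).
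\end{equation}

\emph{Step 5. Iteration.} Let $L_3=L_0L_2+L_1$. By \eqref{eq:cov}, \eqref{eq:BR} and \eqref{eq:F}, the norm $\|1_{s<-L_0L_2T}B_+\Psi^T\|$ equals $\ell(L_3T)$ up to a negligible error. Lemma~\ref{lem:late} and \eqref{eq:Xell} thus give
\[
\ell(L_3T)\le C\delta_1^{1/24}\,\ell(T)+O(T^{-1/2+3\eps/2}).
\]
Here $C$ and $L_3$ depend neither on $\delta_1$ nor on $\psi$. We fix $\delta_1$ so small that $C\delta_1^{1/24}\le1/L_3$. Iterating gives $\ell(T)=O(T^{-1/2+3\eps/2})$, and (4) follows from \eqref{eq:Xell}.
\end{proof}

\section{Proof of Asymptotic Completeness}\label{sec:proof}

For $\kappa>0$, let $\phi_\kappa(\xi)$ be the normalized non-negative ground state whenever $E_\kappa(\xi)$ is a simple isolated eigenvalue, and let $\phi_\kappa(\xi)=0$ otherwise. Define contractions $I_\kappa:L^2(\R^3)\to\cH$ and $\cM_\kappa:L^2(\R^3)\otimes\cF_\kappa\to\cH^+$ by
\[
(I_\kappa y)(\xi)=y(\xi)\phi_\kappa(\xi),\qquad\cM_\kappa=Y_\kappa(\Pi_\kappa I_\kappa\otimes1).
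\]
Thus $\cM_\kappa$ adds outgoing bosons to a particle that is dressed down to frequency $\kappa$. We first show that it describes the scattering of soft bosons.

Let $\sigma$ be small, $m=\sigma^{-10\eps}$ and $\sigma/m\le\kappa<\sigma$. For $\Phi\in L^2(\cU;\cF_{(\kappa,\sigma]})$ put
\begin{gather*}
(J\Phi)(\xi)=\phi_\sigma(\xi)\otimes W(f_\xi1_{(\kappa,\sigma]})\Phi(\xi),\qquad\Phi^\flat(p,K)=\Phi\Big(p+\sum_{k\in K}k,\,K\Big),\\
\tn{\Phi}^2=\|\Phi\|^2+m^{44}\sigma^{-1}\|1_{s<-S}A_0\Phi\|^2,\qquad S=m^{88}/\sigma .
\end{gather*}
The map $J$ is an isometry into $\cH$. By Proposition~\ref{prop:static}(1) and (2), its fibers satisfy
\begin{equation}\label{eq:Jcont}
\|(J(\xi)-J(\xi'))1(N\le m)\|\le C\big(\sigma^{-2/3}|\xi-\xi'|+m|\xi-\xi'|^{1/2}\big).
\end{equation}

\begin{lem}\label{lem:soft}
If $\Phi$ has at most $m$ bosons and is supported in $|\xi-\xi_0|\le\delta_0/4$, then
\[
\|J\Phi-\cM_\kappa\Phi^\flat\|\le Cm^{-1}\tn{\Phi}.
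\]
Moreover, $\|(1-\Pi_\kappa)I_\kappa y\|\le Cm^{-4}\|y\|$ for $y$ supported in $|\xi-\xi_0|\le\delta_0/3$.
\end{lem}
\begin{proof}
\emph{Step 1. One outgoing boson.} Here we allow support in $|\xi-\xi_0|\le\delta_0/3$ and normalize $\tn\Phi=1$. Let $\delta=m^{24}\sigma$, $J'=1(X\le\delta)J$, $\Psi=J\Phi$ and $\Psi'=J'\Phi$. Let $D$ be as in Proposition~\ref{prop:static}(4). Then $\|D\Psi\|+\|\Hs\Psi\|\le Cm\sigma\|\Phi\|$, and \eqref{eq:upper} gives
\begin{equation}\label{eq:JX}
\ip{\Psi,X\Psi}\le\ip{\Psi,D\Psi}+Cm^2\sigma^{4/3}\|\Phi\|^2,\qquad\|\Psi-\Psi'\|\le Cm^{-11}\|\Phi\| .
\end{equation}
Put $\alpha=w_{4\delta/\gamma}\widetilde A\Psi'$ and
\[
\alpha_0=1_{(0,\sigma]}\widetilde A\Psi=JA_0\Phi-g(1-n\cdot V)^{-1}1_{(0,\kappa]}\Psi .
\]
Then $\|\alpha_0\|_V^2=\ip{\Psi,D\Psi}$ and $\ip{\alpha_0,\alpha}_V=\ip{D\Psi,\Psi'}$. The transform of the indicator function of an interval is bounded by $2/|s|$, so $\|1_{s<-S}\alpha_0\|\le C\sigma^{1/2}m^{-22}$. We expand
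\[
\|A_+\Psi'-\alpha_0\|_V^2=\big(\|A_+\Psi'\|_V^2-\|\alpha_0\|_V^2\big)-2\re\ip{\alpha_0,\alpha-\alpha_0}_V-2\re\ip{\alpha_0,A_+\Psi'-\alpha}_V .
\]
The first term is at most $C(m^2\sigma^{4/3}+\delta^{3/2})$, by \eqref{eq:sum1} and \eqref{eq:JX}. The second is at most $C\sigma m^{-10}$, by \eqref{eq:JX}. We split the third at $s=-S$. By \eqref{eq:enss}, \eqref{eq:sum1} and \eqref{eq:sum2}, it is at most
\[
C(m\sigma)^{1/2}\delta^{7/12}(\delta S)^4+C\sigma^{1/2}m^{-22}\delta^{1/2}\le C\sigma^{13/12}m^{463}+C\sigma m^{-10}.
\]
Since $\sigma=m^{-10000}$, the total is at most $C\sigma m^{-10}$. Now restrict to $\omega>\kappa\ge\sigma/m$ and divide by $\omega$. Multiply by $e^{-ik\cdot x}$ and commute this factor with $J$, using \eqref{eq:Jcont}. Finally replace $J$ by $J'$, using \eqref{eq:JX}. The result is
\begin{equation}\label{eq:one}
\int_{|k|>\kappa}\|b_{+,k}J'\Phi-J'b_k\Phi\|^2dk\le Cm^{-9}\tn\Phi^2 .
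\end{equation}

\emph{Step 2. All outgoing bosons.} If $\Phi=y$ has no bosons, then \eqref{eq:one} bounds the expected number of outgoing bosons above $\kappa$ in $J'y$. By \eqref{eq:JX} and Proposition~\ref{prop:static}(3),
\[
\|(1-\Pi_\kappa)J'y\|+\|J'y-I_\kappa y\|\le Cm^{-9/2}\|y\|.
\]
This proves the second claim.

Let $Z_j$ be the $j$-boson component of $Y_\kappa^*$. Then $Z_0=\Pi_\kappa$ and $(Z_j\Psi)(k,\cdot)=j^{-1/2}Z_{j-1}b_{+,k}\Psi$. Suppose $\Phi$ has exactly $j$ bosons, where $1\le j\le m$, and put
\[
d_j(\Phi)=\|Z_jJ'\Phi-(\Pi_\kappa I_\kappa\otimes1)\Phi^\flat\|.
\]
Regard $\Phi_1=j^{-1/2}b_k\Phi$ as a vector with $j-1$ bosons and an auxiliary variable $k$. Then $\Phi_1^\flat=\Phi^\flat(k,\cdot)$. Also $\tn{\Phi_1}\le\tn\Phi$, because the second term of $\tn\cdot^2$ is the second quantization of a non-negative one-boson operator. So \eqref{eq:one} gives
\[
d_j(\Phi)\le Cj^{-1/2}m^{-9/2}\tn\Phi+d_{j-1}(\Phi_1).
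\]
The momentum support moves by at most $m\sigma$ in total, so we may iterate. This gives $d_j(\Phi)\le Cm^{-4}\tn\Phi$. By the second claim, $\|\cM_\kappa\Phi^\flat\|\ge(1-Cm^{-4})\|\Phi\|$. Hence
\[
\|J'\Phi-\cM_\kappa\Phi^\flat\|^2\le\|\Phi\|^2-\|\cM_\kappa\Phi^\flat\|^2+2d_j(\Phi)\|\Phi\|\le Cm^{-4}\tn\Phi^2 .
\]
We sum over $0\le j\le m$ by the Cauchy--Schwarz inequality and use \eqref{eq:JX} once more.
\end{proof}

Next we remove the infrared cutoff in $\cM_\kappa$. Write $[\Theta]=\sup_{q\ne0}|q|^{-1/2}\|\Theta(\cdot+q)-\Theta\|$.

\begin{lem}\label{lem:limit}
Let $\sigma$ be small, and let $\Theta\in L^2(\R^3;\cF_\sigma)$ be supported in $|p-\xi_0|\le\delta_0/4$, with $[\Theta]<\infty$. Put $\Theta_\kappa(p)=\Theta(p)\otimes W(-f_p1_{(\kappa,\sigma]})\Omega$. Then $\cM_\kappa\Theta_\kappa$ converges as $\kappa\to0$, and
\[
\big\|\cM_\sigma\Theta-\lim_{\kappa\to0}\cM_\kappa\Theta_\kappa\big\|\le C\big(\sigma^{10\eps}\|\Theta\|+\sigma^{1/2}[\Theta]\big).
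\]
\end{lem}
\begin{proof}
First let $\sigma/2\le\kappa<\sigma$. For a scalar function $y$ put $\Phi(\xi)=y(\xi)W(-f_\xi1_{(\kappa,\sigma]})\Omega$, so that $J\Phi=I_\sigma y$. The boson number of $\Phi$ is Poisson distributed with bounded mean, and $A_0\Phi=-g(1-n\cdot V)^{-1}1_{(\kappa,\sigma]}\Phi$. Hence $\tn\Phi\le C\|y\|$. Lemma~\ref{lem:soft}, applied to $1(N\le m)\Phi$, gives
\[
\|I_\sigma y-\cM_\kappa\Phi^\flat\|\le C\sigma^{10\eps}\|y\| .
\]
The vector $\cM_\kappa\Phi^\flat$ lies in $\cK_\sigma$, so we may replace $I_\sigma$ by $\Pi_\sigma I_\sigma$. Tensoring with $\cF_\sigma$ and applying $Y_\sigma$, we get $\|\cM_\sigma\Theta-\cM_\kappa\Theta'\|\le C\sigma^{10\eps}\|\Theta\|$. Here $\Theta'$ is $\Theta_\kappa$ with $p$ shifted by the total momentum of the bosons in $(\kappa,\sigma]$.

If there are $j$ such bosons, the shift is at most $j\sigma$. The $j$-boson component of the coherent vector, and its $\frac12$-H\"older constant in $p$, are pointwise bounded by $C^{j+1}(j!)^{-1/2}\prod_i|k_i|^{-3/2}$. Summing over $j$ gives
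\[
\|\Theta'-\Theta_\kappa\|\le C\sigma^{1/2}([\Theta]+\|\Theta\|),\qquad[\Theta_\kappa]\le[\Theta]+C\|\Theta\|.
\]
We apply these estimates at the scales $2^{-j}\sigma$. The errors are summable, and the lemma follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
\emph{The wave operator.} For $\Phi\in\cH_\as$ we define
\begin{equation}\label{eq:M}
M_+\Phi=\lim_{\kappa\to0}\cM_\kappa\,W(-f_p^\kappa)\,\Gamma(1_{(\kappa,\infty)})\,\Phi .
\end{equation}
If $\Phi=W(f_p^\sigma)\Theta$ with $\Theta$ as in Lemma~\ref{lem:limit}, this is the limit in that lemma. As $\xi_0$ runs through $\cO$ and $\sigma\to0$, such vectors span a dense subspace. So the limit \eqref{eq:M} exists for all $\Phi$. By Lemma~\ref{lem:soft}, $(1-\Pi_\kappa)I_\kappa\to0$ in norm on functions supported in a fixed compact subset of $\cO$. Hence $M_+$ is an isometry.

If $h$ is supported in $|k|>\kappa$, then $W_+(h)\cM_\kappa=\cM_\kappa W(h)$. This gives the first intertwining relation. By \eqref{eq:split} and Lemma~\ref{lem:crude}, $\|XI_\kappa y\|\le C\kappa\|y\|$ on compact sets. So
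\[
U(t,z)\cM_\kappa-\cM_\kappa\,e^{-itE(p)+iz\cdot p}\,\Gamma(e^{-it\omega+iz\cdot k})\longrightarrow0
\]
in norm on compact subsets of $\cO$, which gives the second relation.

Let $O_t=e^{itH}e^{iq\cdot x/t}e^{-itH}=e^{iq\cdot x/t}e^{itH(P+q/t)}e^{-itH}$, and let $O$ be a weak limit point as $t\to\infty$. Since $O_t$ commutes with $W_t(h)$, we have $Y_\kappa^*OY_\kappa=\Pi_\kappa O\Pi_\kappa\otimes1$. By \eqref{eq:Xi} with $k=-q/t$, $\tau=t$ and $\delta=\kappa$,
\[
\|(O-e^{iq\cdot\nabla E(P)})I_\kappa y\|\le C|q|^{1/2}\kappa^{1/6}\|y\|
\]
on compact subsets of $\cO$. Thus $M_+^*OM_+=e^{iq\cdot\nabla E(p)}$. As $O_tM_+$ and $M_+e^{iq\cdot\nabla E(p)}$ are isometries, the former converges strongly to the latter. This proves (1).

\emph{Completeness.} Let $\Pi$ be the projection onto $\cH^+\ominus\Ran M_+$. It commutes with $H$ and with all $W_+(h)$. Fix $\xi_0\in\cO$ and a smooth vector $\psi$, and let $\Psi=\Psi^T$ be as in Proposition~\ref{prop:relax}. We show that $(\Pi\otimes1)\Psi\to0$ as $T\to\infty$. Put
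\[
\sigma=T^{-1+4\eps},\qquad\kappa=T^{-1-\eps},\qquad\Phi=1(N\le m)J^*\Psi .
\]
Then $m\ge T^{9\eps}$ and $\sigma/\kappa=T^{5\eps}$.

First, $\Psi-J\Phi\to0$. Indeed, $J1(N\le m)J^*$ is the product of three commuting projections: the projection $Q$, the projection onto the vacuum of $\cF_{(0,\kappa]}$, and the projection onto
\[
\int_{\kappa<|k|\le\sigma}(a_k-f_P(k))^*(a_k-f_P(k))\,dk\le m .
\]
The second is asymptotically trivial on $\Psi$ by Proposition~\ref{prop:relax}(3). For the other two, Proposition~\ref{prop:relax}(4) allows us to replace $\Psi$ by $1(X\le\gamma\sigma/4)\Psi$. For this vector, Proposition~\ref{prop:static}(4) shows that $Q^\perp$ is small and that the integral has expectation at most $C\sigma/\kappa=o(m)$.

Second, $\tn\Phi=O(1)$. We have $A_0\Phi=1(N\le m-1)J^*1_{(\kappa,\sigma]}\widetilde A\Psi$, so
\[
\|1_{s<-S}A_0\Phi\|\le\|1_{s<-S}1_{(\kappa,\sigma]}\,w_\sigma A_0\Psi\|+O(S^{-1/2}).
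\]
Let $S'=m^{44}/\sigma$, which lies between $2L_2T$ and $T^2$. By Proposition~\ref{prop:relax}(2), $\|1_{|s|>S'}w_\sigma A_0\Psi\|=O(S'^{-1/2})$. By Lemma~\ref{lem:crude}, $\|w_\sigma A_0\Psi\|^2\le C\ip{\Psi,(X+\sigma)\Psi}=O(\sigma)$. The Hilbert--Schmidt norm of $1_{s<-S}1_{(\kappa,\sigma]}1_{|s|\le S'}$ on $L^2(\R)$ is at most $C(S'/S)^{1/2}$. Together these give $\|1_{s<-S}A_0\Phi\|=O(\sigma^{1/2}m^{-22})$, as required.

By Lemma~\ref{lem:soft}, we conclude that $\Psi-\cM_\kappa\Phi^\flat\to0$. Now put
\[
\Theta=\big(1(N\le m)J^*\,w(8|P-\xi_0|/\delta_0)\,1_{|x|\le L_2T}\Psi\big)^\flat .
\]
Then $\Theta-\Phi^\flat$ is negligible. The cutoff in $x$ and \eqref{eq:Jcont} give $[\Theta]=O(T^{1/2})$. By Lemma~\ref{lem:limit} at scale $\kappa$, the distance of $\cM_\kappa\Theta$ from $\Ran M_+\otimes\cF(\fk)$ is
\[
O\big(\kappa^{10\eps}+(\kappa T)^{1/2}\big)\longrightarrow0 .
\]
Hence $\|\Pi\psi\|=\|(\Pi\otimes1)\Psi^T\|\to0$, that is, $\psi\in\Ran M_+$.

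By density, $\Ran1_{\Delta(\xi_0)}(H,P)\subset\Ran M_+$. The open set $\Delta=\bigcup_{\xi_0\in\cO}\Delta(\xi_0)$ is a countable union of such sets, so $\Ran1_\Delta(H,P)\subset\Ran M_+$. Part (2) now follows from the intertwining relation for $U(t,z)$.
\end{proof}

\appendix
\section{Non-Stationary Phase for Operator-Valued Phases}

\begin{lem}\label{lem:app}
Let $L(\omega)$, $\omega\in\R$, be a norm smooth family of bounded selfadjoint operators whose derivatives of positive order are bounded, and let $c>\sup\|L'\|$. Let $0<\kappa\le1$. Let $Z(\omega)$ be a smooth family of bounded operators, supported in an interval of length at most $C\kappa$, with $\|Z^{(j)}\|\le C_j\kappa^{-j}$ for all $j$. Then, for all $j$,
\[
\Big\|\int e^{i\omega s}Z(\omega)e^{itL(\omega)}d\omega\Big\|\le C'_j\,\kappa\,(1+\kappa|s|)^{-j}\qquad\text{if }|s|\ge c|t| .
\]
\end{lem}
\begin{proof}
We may assume $s\ge1/\kappa$. Extend $L$ and $Z$ to $z=\omega+iy$ by their Taylor polynomials of order $j$ in $iy$. Multiply the extension of $Z$ by a smooth cutoff to $|y|\le c_0\kappa$ that equals one for $|y|\le c_0\kappa/2$. Then
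\[
\|\bar\partial L\|\le Cy^j,\qquad\|\bar\partial Z\|\le C\kappa^{-1-j}y^j,\qquad\|\operatorname{Im}L\|\le(\sup\|L'\|+Cy^2)\,y\qquad(0\le y\le c_0\kappa).
\]
If $c_0$ is small, then $|e^{izs}|\,e^{|t|\|\operatorname{Im}L(z)\|}\le e^{-c_1sy}$ for some $c_1>0$. By the formulas of Stokes and Duhamel, the integral is bounded by
\[
C\kappa\int_0^\infty e^{-c_1sy}(\kappa^{-1-j}+|t|)\,y^j\,dy\le C\kappa(\kappa s)^{-j}.\qedhere
\]
\end{proof}

\section{Regular Representations of the Weyl Relations}\label{app:ccr}

Let $W'$ be a regular representation of the Weyl relations over a pre-Hilbert space $\mathfrak h$. Let $a'(h)$ be its annihilation operators and $\cK$ their joint kernel. Then $Y(\psi\otimes W(h)\Omega)=W'(h)\psi$ defines an isometry on $\cK\otimes\cF(\overline{\mathfrak h})$. Its range contains every vector $\Psi$ for which $\sum_j\|a'(h_j)\Psi\|^2$ is bounded uniformly over finite orthonormal families $(h_j)$ in $\mathfrak h$. See \cite[Section 4]{DG00}. In Section~\ref{sec:relax} we use this with $\mathfrak h=C_0^\infty(\{|k|>\kappa\})$, where the sum is at most $\kappa^{-1}\|B_+\Psi\|^2$.

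If $\mathfrak h=\fk$ has finite dimension, then $Y$ is unitary by the Stone--von Neumann theorem. An isometry $R:\cF(\fk)\to\cF(\fk)\otimes\cF(\fk)$ then induces the isometry $(Y\otimes1)(1\otimes R)Y^*$. It intertwines $\Pi$ and $\Pi\otimes1$ for every $\Pi$ that commutes with $W'$.

Suppose that $W_t\to W_+$ strongly on $\cH^+$. The matrix units of the occupation number basis of $\cF(\fk)$ are integrals of $W(h)$ against Schwartz functions on $\fk$. So the operators they induce converge strongly on $\cH^+$, by dominated convergence. If $R$ preserves the total boson number, then $1(N\le j)$ and the components of $R1(N\le j)$ are finite combinations of matrix units. The projections induced by $1(N\le j)$ in the representation $W_+$ tend strongly to one as $j\to\infty$. Hence $R_t\to R_+$ strongly on $\cH^+$.

\end{document}
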